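\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\T}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\hvol}{\widehat{\rm vol}}
\newcommand{\lct}{{\rm lct}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\reg}{{\rm reg}}

\begin{document}

\title[Envelopes and the normalized volume]{Plurisubharmonic envelopes and the
normalized volume: sharp exponential estimates on log terminal spaces}
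\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the optimal exponents in the Brezis--Merle and Moser--Trudinger
inequalities for the complex Monge-Amp\`ere operator near a log terminal
singularity are given by its normalized volume, as conjectured by Guedj and
Trusiani. The singularity need not be isolated.

Plurisubharmonic envelopes reduce both inequalities to a bound on a compact family
of functions. We obtain this bound by extending the semicontinuity theorem of
Demailly and Koll\'ar to log terminal spaces. The extension also holds in families.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Exponential integrability of plurisubharmonic (psh) functions has been central to
the study of positively curved K\"ahler-Einstein metrics since Tian introduced the
$\alpha$-invariant \cite{Tia87}. Its local form is well understood on a bounded
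hyperconvex domain $\Omega\subset\C^n$. Normalize
$dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that $(dd^c\log|z|^2)^n=\delta_0$.
Following work of Demailly \cite{Dem09},
\AA hag-Cegrell-Ko{\l}odziej-Pham-Zeriahi \cite{ACKPZ09} proved a Brezis--Merle
inequality: if $\alpha<n$, then $\int_\Omega e^{-\alpha u}dV$ is uniformly bounded
over psh functions $u$ with zero boundary values and Monge-Amp\`ere mass at most $1$.
Berman-Berndtsson \cite{BB22} established the corresponding Moser--Trudinger
inequality for all subcritical exponents, and Deng-Wang-Wang-Zhou \cite{DWWZ26} have
recently reached the critical one.

K\"ahler-Einstein theory extends to varieties with log terminal singularities
\cite{EGZ09,BBEGZ19}. Guedj and Trusiani \cite{GT23} initiated its local study in
positive curvature. On a strongly pseudoconvex neighborhood $\Omega$ of an isolated
log terminal singularity $p$, equipped with an adapted measure $\mu$, they solve
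\begin{equation}\label{eq:KE}
(dd^c u)^n=\frac{e^{-\gamma u}\mu}{\int_\Omega e^{-\gamma u}d\mu},
\qquad u_{|\partial\Omega}=0, \tag{KE}
\end{equation}
whenever $\gamma$ lies below the threshold of the Moser--Trudinger inequality. They
conjecture that this threshold, and the one in the Brezis--Merle inequality, are
computed by the normalized volume of $p$, an algebraic invariant introduced by Li
\cite{Li18}.

\medskip

This article proves their conjecture. We work with a connected normal complex space
$X$ of dimension $n$ and an effective $\mathbb Q$-divisor $\Delta$ such that
$K_X+\Delta$ is $\mathbb Q$-Cartier. A local generator $\sigma$ of $r(K_X+\Delta)$
defines a measure $\mu_\sigma=(i^{rn^2}\sigma\wedge\bar\sigma)^{1/r}$ on $X_\reg$,
which we extend by zero. We fix an {\it adapted measure} $\mu$, that is, one which
is locally the product of $\mu_\sigma$ and a smooth positive function. The pair
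$(X,\Delta)$ is (Kawamata) {\it log terminal} when $\mu$ is locally finite.

The singularity exponent of a psh function $\f$ at $x$ is
$$
c_x(\f):=\sup\{c\geq 0,\ e^{-c\f}\text{ is $\mu$-integrable near }x\}.
$$
For an ideal $\fa=(f_1,\dots,f_k)\subset\cO_{X,x}$ we write $|\fa|^2=\sum|f_i|^2$ and
$\lct(\fa)=c_x(\log|\fa|^2)$. The {\it normalized volume} is
$$
\hvol(x):=\inf\{\lct(\fa)^n e(\fa),\ \fa\text{ is $\fm_x$-primary}\},
$$
where $e(\fa)$ is the Hilbert-Samuel multiplicity. By a theorem of Liu \cite{Liu18}
this agrees with Li's definition for algebraic germs, in particular for isolated
singularities. At a smooth point outside $\Delta$ it equals $n^n$ \cite{dFEM04}.

A domain $\Omega\Subset X$ is {\it hyperconvex} if it has a continuous psh exhaustion
$\rho_\Omega:\Omega\to[-1,0)$. For a bounded psh function $u\leq 0$ on $\Omega$ we set
$$
M(u):=\int_\Omega(dd^cu)^n,\qquad E(u):=\int_\Omega(-u)(dd^cu)^n .
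$$
Let $\T(\Omega)$ be the set of bounded psh functions which tend to $0$ at
$\partial\Omega$ and have finite mass $M$, and let $\T_1(\Omega)$ be the subset where
$M\leq 1$. The two thresholds are
\begin{align*}
\alpha(\Omega)&:=\sup\Big\{\alpha\geq0,\ \sup_{u\in\T_1(\Omega)}
\int_\Omega e^{-\alpha u}d\mu<+\infty\Big\},\\
\gamma(\Omega)&:=\sup\Big\{\gamma\geq0,\ \sup_{u\in\T(\Omega)}
\Big(\log\int_\Omega e^{-\gamma u}d\mu-\frac{\gamma}{n+1}E(u)\Big)<+\infty\Big\}.
\end{align*}

\begin{thmA}
Let $(X,\Delta)$ be a log terminal pair with $X$ Stein, and let $\Omega\Subset X$ be
a hyperconvex domain. Then $\hvol$ is lower semicontinuous on $X$,
$$
\min_{\overline\Omega}\hvol\ \leq\ \alpha(\Omega)^n\ \leq\ \inf_\Omega\hvol,
\qquad\text{and}\qquad \gamma(\Omega)=\frac{n+1}{n}\,\alpha(\Omega).
$$
In particular, if $\Delta=0$ and $p\in\Omega$ is the only singular point of $X$ in
$\overline\Omega$, then
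$$
\alpha(\Omega)=\hvol(p)^{1/n}\qquad\text{and}\qquad
\gamma(\Omega)=\frac{n+1}{n}\,\hvol(p)^{1/n}.
$$
\end{thmA}

The last two equalities are the conjecture of \cite{GT23}. By the existence theorem
recalled above, they imply that \eqref{eq:KE} is solvable for all
$0<\gamma<\frac{n+1}{n}\hvol(p)^{1/n}$. For an arbitrary point $x$ of a log terminal
pair, Theorem A shows that $\alpha(\Omega)^n\to\hvol(x)$ as $\Omega$ shrinks to $x$.
We do not address the Moser--Trudinger inequality at the endpoint
$\gamma=\gamma(\Omega)$.

\smallskip

The main difficulty is to pass from the integrability of each function to a uniform
bound. On a manifold this is done by the semicontinuity theorem of Demailly-Koll\'ar
\cite{DK01}. One cannot simply apply it on a resolution of $X$: the pull-back of
$\mu$ vanishes along divisors of positive discrepancy, and the theorem is false for
such measures. On the disc, for instance, $|z|^2|z-\e|^{-3}$ is integrable for $\e=0$
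and for no other small $\e$. We show that semicontinuity nevertheless holds on $X$.

\begin{thmB}
Let $(X,\Delta)$ be a log terminal pair and let $\f_j$ be psh functions converging in
$L^1_{\rm loc}$ to a psh function $\f$. If $x\in X$ and $0<c<c_x(\f)$, then
$$
\int_V|e^{-c\f_j}-e^{-c\f}|\,d\mu\longrightarrow0
$$
for some neighborhood $V$ of $x$.
\end{thmB}

Theorem B follows from a stability estimate with explicit constants (Proposition
\ref{prop:stab}), which also applies when the space varies (Theorem
\ref{thm:family}). It implies that Tian's invariant of a polarized log terminal pair
is its global log canonical threshold (Corollary \ref{cor:tian}).

\medskip

\noindent{\it Comparison with other works.}
The proofs in \cite{ACKPZ09,BB22} go by induction on the dimension, and the one in
\cite{DWWZ26} rests on radial symmetry in the ball. A general singularity has neither
a product structure nor symmetries.

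Guedj and Trusiani proved, for isolated singularities, that
$\frac{n+1}{n}\alpha(\Omega)\leq\gamma(\Omega)\leq\frac{n+1}{n}\hvol(p)^{1/n}$. They
also gave a non-sharp lower bound on $\alpha(\Omega)$, and obtained the conjectured
value for a special class of singularities which they call admissible. Their paper and
its appendix by Boucksom compare the exponent of an individual function with its mass.
Our Proposition \ref{prop:limit} is a version of this for arbitrary log terminal
pairs. The plan of combining an algebraic inequality with Bergman kernel approximation
and semicontinuity is due to Demailly \cite{Dem09}.

Our use of envelopes comes from the approach of Guedj-Lu \cite{GL21} to uniform
estimates (see also \cite{DGL21}). They compose a potential with a concave weight
$\chi$, take the psh envelope, and bound its Monge-Amp\`ere measure on the contact
set, so that the envelope falls into a compact family. We do this with the weights
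$\chi(t)=\min(t+s,0)$, and no constant is lost. The same envelopes handle the boundary
of $\Omega$, convert energy into mass, and provide the functions that show optimality.
For $s=0$ they are the subextensions of Cegrell-Zeriahi \cite{CZ03}.

The proof of Theorem B differs from that of \cite{DK01} even when $X$ is smooth. It
consists in solving one $\bar\partial$-equation whose datum is a cut-off along level
sets, a device used by Guan-Zhou \cite{GZ15} for openness and semicontinuity on
domains of $\C^n$. We cut off along the difference $\f_j-\f$, and draw the required
positivity from the weight $\log(e^{\f_j}+e^{\f})$.

\section{Plurisubharmonic envelopes}

\subsection{Monge-Amp\`ere operators on normal spaces}

\subsubsection{Bounded functions}

A function on $X$ is psh if it is the restriction of a psh function in local
embeddings $X\hookrightarrow\C^N$, and is not identically $-\infty$ on any open set.
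As $X$ is normal, pulling back to a resolution identifies psh functions on $X$ with
psh functions on the resolution (see \cite{FN80,Dem85}). The space $L^1_{\rm loc}$
refers to the area measure $dV$ of local embeddings. On a connected open set, a
sequence of negative psh functions either tends to $-\infty$ locally uniformly or has
a subsequence converging in $L^1_{\rm loc}$.

Monge-Amp\`ere measures of bounded psh functions can be computed on a resolution, and
they do not charge analytic subsets. The results of Bedford-Taylor \cite{BT82}
therefore carry over to $X$. We use quasi-continuity, convergence along monotone
sequences, and integration by parts when one factor has compact support. We also use
the contact inequality (see \cite[Lemma 1.3]{GL21}): if $v\leq w$ are bounded psh
functions, then
\begin{equation}\label{eq:contact}
1_{\{v=w\}}(dd^cv)^n\leq 1_{\{v=w\}}(dd^cw)^n .
\end{equation}

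\subsubsection{Isolated poles}

Let $\f$ be psh near $x$ and locally bounded outside $x$. The measure $(dd^c\f)^n$ is
still well defined \cite{Dem85}. It gives a small neighborhood $V$ of $x$ the same
mass as $(dd^c\max(\f,-t))^n$ does, as soon as $\f\geq-t$ near $\partial V$. We denote
by $M_x(\f)$ its mass at the point $x$. The following facts are classical.

\begin{lem}\label{lem:pole}
Let $\f,\psi,\f_k$ be psh near $x$ and locally bounded outside $x$.
\begin{enumerate}
\item If $\f\leq\psi+O(1)$ and $\psi(x)=-\infty$, then $M_x(\psi)\leq M_x(\f)$.
\item If $\fa$ is $\fm_x$-primary, then $M_x(\log|\fa|^2)=e(\fa)$.
\item If $\f_k\geq\psi$ is a monotone sequence converging a.e.\ to $\f$, then
$(dd^c\f_k)^n$ converges weakly to $(dd^c\f)^n$. In particular
$\limsup M_x(\f_k)\leq M_x(\f)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $V$ and $0<\lambda<1$. For $C$ large, $\max(\f,\lambda\psi-C)$ equals $\f$
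near $\partial V$, and it equals $\lambda\psi-C$ near $x$. Stokes' theorem gives
$\int_V(dd^c\f)^n\geq\lambda^nM_x(\psi)$.

(2) Let $(g_1,\dots,g_n)$ be a reduction of $\fa$. Then $\log|g|^2=\log|\fa|^2+O(1)$,
and $e(\fa)$ is the degree of the finite germ $g:(X,x)\to(\C^n,0)$. This degree is
$M_x(\log|g|^2)$, so we conclude by (1).

(3) Against a test function which is constant near $x$, we may replace $\f_k$ by
$\max(\f_k,-t)$ with $t$ independent of $k$, and use the bounded case. Such test
functions are dense for the uniform norm.
\end{proof}

\subsubsection{Mass and energy}

Let $\Omega\Subset X$ be a hyperconvex domain.

\begin{lem}\label{lem:mono}
If $u\in\T(\Omega)$ and $v$ is psh with $u\leq v\leq0$, then $v\in\T(\Omega)$,
$$
M(v)\leq M(u)\quad\text{and}\quad
E(v)+(n+1)\int_\Omega(v-u)(dd^cv)^n\leq E(u).
$$
\end{lem}

\begin{proof}
Suppose first that $v=u$ near $\partial\Omega$. Then $M(v)=M(u)$, and integration by
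parts gives
$$
E(u)-E(v)=\sum_{j=0}^nI_j,\qquad I_j=\int_\Omega(v-u)(dd^cu)^j\wedge(dd^cv)^{n-j}.
$$
The sum is at least $(n+1)I_0$, since
$$
I_{j+1}-I_j=\int_\Omega d(v-u)\wedge d^c(v-u)\wedge(dd^cu)^j\wedge(dd^cv)^{n-1-j}\geq0 .
$$
In general we apply this to $\max(u,v-\delta)$, which increases uniformly to $v$ as
$\delta\searrow0$. The positive measures involved converge weakly, and total mass is
lower semicontinuous.
\end{proof}

\subsection{Envelopes}

Let $D\Subset X$ be a hyperconvex domain such that $D=\Omega$ or $\Omega\Subset D$.
Let $u$ be a bounded psh function on $\Omega$ which tends to $0$ at $\partial\Omega$.

\begin{defi}
For $s\geq0$, let $h_s$ be equal to $\min(u+s,0)$ on $\Omega$ and to $0$ on
$D\setminus\Omega$. We set
$$
P_D(u,s):=\sup\{v,\ v\text{ is psh on $D$ and }v\leq h_s\}.
$$
\end{defi}

The next statement adapts \cite[Lemma 1.7]{GL21} to these obstacles.

\begin{lem}\label{lem:key}
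The function $w=P_D(u,s)$ is psh, bounded, and tends to $0$ at $\partial D$. It
satisfies $w\leq u+s$ on $\Omega$. The measure $(dd^cw)^n$ is carried by
$\Omega\cap\{w=u+s\}$, and
$$
\int_D(dd^cw)^n\leq\int_{\{u<-s\}}(dd^cu)^n .
$$
\end{lem}

\begin{proof}
The obstacle $h=h_s$ is upper semicontinuous. Hence the upper semicontinuous
regularization of $w$ lies below $h$, and $w$ is psh. We have $u\leq w\leq0$ if
$D=\Omega$, and $C\rho_D\leq w\leq0$ for $C$ large if $\Omega\Subset D$.

Choose continuous functions $g_i\leq0$ on $D$ decreasing to $h$. Their psh envelopes
$w_i$ decrease to $w$. By balayage in small balls of $D_\reg$
\cite[Corollary 9.2]{BT82}, the measure $(dd^cw_i)^n$ vanishes on the open set
$\{w_i<g_i\}$. Thus
$$
\int\eta\,(h-w_i)(dd^cw_i)^n\leq0
$$
for each test function $\eta\geq0$ on $D_\reg$. As $h$ is bounded and
quasi-continuous, we can let $i\to+\infty$. Since $w\leq h$, we find that $(dd^cw)^n$
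is carried by $\{w=h\}$.

There is nothing more to prove if $w\equiv0$. Otherwise $w<0$ on $D$ by the maximum
principle, so $\{w=h\}$ is contained in $\Omega\cap\{u<-s\}\cap\{w=u+s\}$. It remains
to apply \eqref{eq:contact} to $w\leq u+s$.
\end{proof}

The energy of $u$ controls the masses of these envelopes with a sharp constant. This
is a local counterpart of the formula for the energy of a test curve in \cite{RWN14}.

\begin{prop}\label{prop:energy}
For all $u\in\T(\Omega)$,
$$
(n+1)\int_0^{+\infty}M(P_\Omega(u,s))\,ds\leq E(u).
$$
\end{prop}

\begin{proof}
The functions $w_s=P_\Omega(u,s)$ increase with $s$ and $w_0=u$. By Lemma
\ref{lem:mono}, $M(w_s)$ is non-increasing. Let $s<t$. By Lemma \ref{lem:key} we have
$w_t=u+t\geq w_s+(t-s)$ almost everywhere for $(dd^cw_t)^n$. Lemma \ref{lem:mono} then
gives
$$
(n+1)(t-s)M(w_t)\leq E(w_s)-E(w_t).
$$
Summing over the intervals $[i\delta,(i+1)\delta]$, $i\geq0$, we obtain
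$(n+1)\int_\delta^{+\infty}M(w_s)ds\leq E(u)$ for every $\delta>0$.
\end{proof}

\section{Semicontinuity of singularity exponents}

This section is devoted to Theorem B. The questions are local, so we take
$\mu=\mu_\sigma$.

\subsection{Adapted measures and $L^2$ estimates}\label{sec:L2}

\begin{defi}
A {\it chart} is a normal closed analytic subset $Z$ of pure dimension $n$ of a ball
$B_{2R}\subset\C^N$, together with an effective $\mathbb Q$-divisor $\Delta$ and a
generator $\sigma$ of $r(K_Z+\Delta)$, such that $dV\leq A\mu_\sigma$ for some
constant $A$.
\end{defi}

We do not require charts to be log terminal. Every point of $X$ is the center of
arbitrarily small charts. Indeed $\sigma$ is a meromorphic pluricanonical form without
zeros on $X_\reg$. So for any linear map $q:\C^N\to\C^n$, the function
\begin{equation}\label{eq:jac}
J_q:=(dq_1\wedge\dots\wedge dq_n)^{\otimes r}/\sigma
\end{equation}
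is holomorphic on $X_\reg$, hence on $X$. Up to a constant, $|J_q|^{2/r}\mu$ is the
pull-back of Lebesgue measure by $q$, and $dV$ is the sum of these pull-backs over the
coordinate projections.

If $\psi\geq0$ is psh on $Z$, $y\in Z$ and $B(y,t)\subset B_{2R}$, the Lelong-Jensen
formula \cite{Dem85} gives the mean value inequality
\begin{equation}\label{eq:mean}
\psi(y)\leq\frac{n!}{\pi^nt^{2n}}\int_{Z\cap B(y,t)}\psi\,dV .
\end{equation}
Taking $\psi=1$ and using $dV\leq A\mu$, we see that $\lct(\fm_y)\leq n$.

Let $h\in\cO(Z)$ vanish on the singular locus and on the support of $\Delta$, but on no
open set. Then $W=Z\setminus\{h=0\}$ is a Stein manifold. A holomorphic function on $W$
which is in $L^2_{\rm loc}(Z,dV)$ extends holomorphically to $Z_\reg$, and then to $Z$
by normality.

On $W$ the volume form $\mu$ is a flat hermitian metric on $K_W^{-1}$, and functions
are $(n,0)$-forms with values in this bundle. The two basic $L^2$ theorems thus read
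as follows.

\smallskip

\noindent{\it H\"ormander's estimate} \cite[Th\'eor\`eme 4.1]{Dem82}. Let $\Phi$ be
smooth and strictly psh on a Stein open set $W'\subset W$. Let $\xi$ and $H\geq 0$ be
smooth real functions with
$i\partial\xi\wedge\bar\partial\xi\leq H\,i\partial\bar\partial\Phi$. Then there is
$f\in\cO(W')$ such that
\begin{equation}\label{eq:horm}
\int_{W'}|f-\xi|^2e^{-\Phi}d\mu\leq\int_{W'}He^{-\Phi}d\mu .
\end{equation}

\noindent{\it The Ohsawa-Takegoshi-Manivel theorem} (\cite[Chapter 13]{Dem12}, applied
to the section $q-q(y)$ of the trivial bundle of rank $n$). Assume that $J_q$ has no
zero on $W$. If $\psi$ is psh on $W$ and $\psi(y)>-\infty$, there is $f\in\cO(W)$ such
that
\begin{equation}\label{eq:OT}
f(y)=1\quad\text{and}\quad
\int_W|f|^2e^{-\psi}d\mu\leq C\,|J_q(y)|^{-2/r}e^{-\psi(y)},
\end{equation}
where $C$ is independent of $\psi$ and of $y\in W$.

\subsection{A splitting lemma}

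We fix a smooth function $\theta:\R\to[0,1]$ with $\theta=0$ on $(-\infty,-2]$,
$\theta=1$ on $[-1,+\infty)$ and $|\theta'|\leq2$. The next lemma corrects the
partition of unity $\theta(u-v)$, $1-\theta(u-v)$ to a holomorphic one.

\begin{lem}\label{lem:split}
Let $u,v\leq0$ be psh on a chart $Z$. Fix $a,b\geq0$ and $0<\e\leq1$, and set
$\lambda=a+b+\e$. Assume that $e^{-\lambda\max(u,v)}$ is locally integrable on
$Z_\reg\setminus{\rm Supp}\,\Delta$. Then there is $f\in\cO(Z)$ such that
$$
\int_Z|f-\theta(u-v)|^2e^{-au-bv}d\mu\leq
\frac{80e^{2a}}{\e}\int_{\{v-2\leq u\leq v-1\}}e^{-\lambda v}d\mu .
$$
\end{lem}

\begin{proof}
We may assume that the right-hand side is finite. On the Stein manifold $W$, choose
smooth strictly psh functions $u_k\searrow u$ and $v_k\searrow v$ (see \cite{FN80}).
Fix a Stein open set $W'\Subset W$.

\smallskip

\noindent{\it The weight.}
Set $w_k=u_k-v_k$, $\tau(t)=\log(1+e^t)$ and
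$$
\Phi_k=au_k+bv_k+\e\log(e^{u_k}+e^{v_k})=au_k+bv_k+\e\,(v_k+\tau(w_k)).
$$
We have $0<\tau'<1$ and
$$
dd^c(v_k+\tau(w_k))=\tau'(w_k)\,dd^cu_k+(1-\tau'(w_k))\,dd^cv_k
+\tau''(w_k)\,dw_k\wedge d^cw_k .
$$
So $\Phi_k$ is strictly psh. Since $\tau''\geq1/10$ on $[-2,-1]$, we can use
\eqref{eq:horm} with $\xi=\theta(w_k)$ and $H=10\,\e^{-1}\theta'(w_k)^2$.

Where $\theta'(w_k)\neq0$ we have $v_k-2\leq u_k\leq v_k$, hence
$\Phi_k\geq\lambda v_k-2a\geq\lambda\max(u,v)-2a$. We obtain $f_k\in\cO(W')$ with
$$
\int_{W'}|f_k-\theta(w_k)|^2e^{-\Phi_k}d\mu\leq
\frac{10e^{2a}}{\e}\int_{W'}\theta'(w_k)^2e^{-\lambda\max(u,v)}d\mu .
$$

\noindent{\it Passing to the limit.}
As $w_k\to u-v$ almost everywhere, dominated convergence shows that the right-hand side
has a limit, which is at most
$$
\frac{40e^{2a}}{\e}\int_{\{v-2\leq u\leq v-1\}}e^{-\lambda v}d\mu .
$$
The weights $\Phi_k$ decrease to a function $\Phi\leq au+bv+\log2$. In particular
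$(f_k)$ is bounded in $L^2_{\rm loc}(W')$, and a subsequence converges locally
uniformly. Fatou's lemma gives the required estimate on $W'$. Exhausting $W$ and
extracting once more, we get it on $W$. The resulting function $f$ lies in
$L^2_{\rm loc}(Z,dV)$, because $dV\leq Ae^{-au-bv}\mu$. It therefore extends to $Z$.
\end{proof}

A first consequence is the subadditivity of exponents, which goes back to \cite{DK01}
on manifolds.

\begin{coro}\label{cor:sub}
If $(X,\Delta)$ is log terminal and $u,v$ are psh near $x$, then
$$
c_x(\max(u,v))\leq c_x(u)+c_x(v).
$$
\end{coro}

\begin{proof}
Otherwise there are $a>c_x(u)$, $b>c_x(v)$ and $0<\e\leq1$ such that
$e^{-(a+b+\e)\max(u,v)}$ is $\mu$-integrable on a chart centered at $x$. We can assume
$u,v\leq0$ there. Let $f$ be given by Lemma \ref{lem:split}.

Where $\theta(u-v)\neq0$ we have $u\geq\max(u,v)-2$. Hence $\theta(u-v)^2e^{-au}$ is
integrable, and so is $|f|^2e^{-au}$. As $a>c_x(u)$, this forces $f(x)=0$. Where
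$\theta(u-v)\neq1$ we have $v=\max(u,v)$. In the same way $|1-f|^2e^{-bv}$ is
integrable, which forces $f(x)=1$. This is a contradiction.
\end{proof}

\subsection{Stability of exponential integrals}

We write $\Vol$ for the volume with respect to $dV$.

\begin{prop}\label{prop:stab}
There is $\kappa_n>0$, depending only on $n$, with the following property. Let
$u,v\leq0$ be psh on a chart $Z\subset B_{2R}$ and let $0<\e\leq1$. Assume that
$e^{-(1+\e)v}$ is locally integrable on $Z_\reg\setminus{\rm Supp}\,\Delta$, and set
$$
\delta:=\frac1\e\int_{\{v-2\leq u\leq v-1\}}e^{-(1+\e)v}d\mu .
$$
If $A\delta+\Vol(u<v-1)\leq\kappa_nR^{2n}$, then
$$
\int_{B_R\cap\{u\leq v-2\}}e^{-u}d\mu\leq2400\,\delta .
$$
\end{prop}

\begin{proof}
Lemma \ref{lem:split} with $a=1$ and $b=0$ provides $f\in\cO(Z)$ such that
\begin{equation}\label{eq:f}
\int_Z|f-\theta(u-v)|^2e^{-u}d\mu\leq600\,\delta .
\end{equation}
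It follows that
$$
\int_Z|1-f|^2dV\leq2\,\Vol(u<v-1)+1200A\delta\leq1200\,\kappa_nR^{2n}.
$$
Take $\kappa_n=\pi^n/(4800\,n!)$. Then \eqref{eq:mean} gives $|1-f|\leq1/2$, hence
$|f|\geq1/2$, on $Z\cap B_R$. Since $\theta(u-v)=0$ on $\{u\leq v-2\}$, the claim
follows from \eqref{eq:f}.
\end{proof}

\begin{proof}[Proof of Theorem B]
After scaling we can assume $c=1$. Choose $0<\e\leq1$ and a small chart
$Z\subset B_{2R}$ centered at $x$ on which $e^{-(1+\e)\f}$ is $\mu$-integrable. By
\eqref{eq:mean} applied to $\max(\f_j,0)$, the $\f_j$ are locally uniformly bounded
above. Subtracting a constant, we can assume that $\f_j,\f\leq0$ on $Z$.

Now $\f_j\to\f$ in measure for $dV$, hence also for the finite measure
$e^{-(1+\e)\f}\mu$. If we take $u=\f_j$ and $v=\f$ in Proposition \ref{prop:stab}, both
$\delta$ and $\Vol(u<v-1)$ thus tend to $0$. With $V=Z\cap B_R$ we get
$$
\int_{V\cap\{\f_j\leq\f-2\}}|e^{-\f_j}-e^{-\f}|\,d\mu
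\leq\int_{V\cap\{\f_j\leq\f-2\}}e^{-\f_j}d\mu\longrightarrow0 .
$$
On $\{\f_j>\f-2\}$ we have $|e^{-\f_j}-e^{-\f}|\leq e^2e^{-\f}$, and dominated
convergence applies.
\end{proof}

\section{Sharp exponential bounds}

We now turn to Theorem A. Here $(X,\Delta)$ is log terminal and $X$ is Stein. We fix a
smooth strictly psh exhaustion $\phi$ of $X$. The connected components of the sets
$\{\phi<t\}$ are hyperconvex, so each compact subset of $X$ lies in a hyperconvex
domain $D\Subset X$.

\subsection{Limits of functions with bounded mass}

\begin{prop}\label{prop:limit}
Let $D\Subset X$ be a hyperconvex domain. Every sequence $(u_j)$ in $\T_1(D)$ has a
subsequence which converges in $L^1_{\rm loc}$ to a psh function $u$, and
$$
c_x(u)\geq\hvol(x)^{1/n}\quad\text{for all }x\in D.
$$
\end{prop}

\begin{proof}
{\it Compactness.}
Shift $\phi$ so that $\phi\leq0$ on $D$, and fix a coordinate ball $B\Subset D_\reg$.
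Suppose that $u_j\to-\infty$ locally uniformly. Given $C>0$, we then have
$\max(u_j,C\phi)=C\phi$ on $B$ for $j$ large. Lemma \ref{lem:mono} gives
$C^n\int_B(dd^c\phi)^n\leq1$, which is absurd for large $C$. So we can assume that
$u_j\to u$ in $L^1_{\rm loc}$. The functions $\tilde u_j=(\sup_{i\geq j}u_i)^*$
decrease to $u$, and they belong to $\T_1(D)$ by Lemma \ref{lem:mono}.

\smallskip

\noindent{\it Reduction to an isolated pole.}
Choose $z_1,\dots,z_N\in\cO(X)$ generating $\fm_x$, scaled so that
$\ell=\log\sum|z_i|^2\leq0$ on $D$. Fix an integer $m\geq1$ and set
$$
\f=\max(u,m\ell).
$$
This is the decreasing limit of the functions $\max(\tilde u_j,m\ell)\in\T_1(D)$. Lemma
\ref{lem:pole}(3) shows that $M_x(\f)\leq1$. By Corollary \ref{cor:sub},
$$
c_x(\f)\leq c_x(u)+c_x(m\ell)\leq c_x(u)+\frac nm .
$$
As $m$ is arbitrary, it is enough to prove that $c_x(\f)\geq\hvol(x)^{1/n}$. We can
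assume that $c_x(\f)$ is finite.

\smallskip

\noindent{\it Multiplier ideals.}
For an integer $k>c_x(\f)$, let $\fa_k\subset\cO_{X,x}$ be the ideal of germs $f$ such
that $|f|^2e^{-k\f}$ is $\mu$-integrable near $x$. It is a proper ideal containing
$\fm_x^{km}$. So it is $\fm_x$-primary, and
\begin{equation}\label{eq:low1}
km\ell\leq\log|\fa_k|^2+O(1)\quad\text{near }x.
\end{equation}

Fix a small connected chart $Z\Subset D$ centered at $x$, and a linear map $q$ with
$J_q\not\equiv0$. We choose the function $h$ of Section \ref{sec:L2} as the product of
$J_q$ and a bounded holomorphic function, with $|h|\leq1$. The psh function
$\rho=\frac1r\log|h|^2\leq0$ does not depend on $k$, and
$|J_q|^{-2/r}\leq Ce^{-\rho}$.

Let $\mathcal H$ be the Hilbert space of those $f\in\cO(Z)$ for which
$\|f\|^2=\int_Z|f|^2e^{-k\f}d\mu$ is finite. Point evaluations are continuous on
$\mathcal H$ by \eqref{eq:mean}. Let $K\subset Z$ be a compact neighborhood of $x$ near
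which the generators of $\fa_k$ are defined and have $x$ as their only common zero. Each
$f\in\mathcal H$ has its germ in $\fa_k$, so $|f|/|\fa_k|$ is bounded on
$K\setminus\{x\}$. By the uniform boundedness principle,
$$
|f(y)|\leq C_k\|f\|\,|\fa_k|(y)\quad\text{for all }f\in\mathcal H,\ y\in K .
$$
We apply this to the function given by \eqref{eq:OT} with $\psi=k\f$, at a point
$y\in K\cap W$, $y\neq x$. Since $\rho=-\infty$ outside $W$, we obtain
\begin{equation}\label{eq:low2}
k\f+\rho\leq\log|\fa_k|^2+O(1)\quad\text{near }x.
\end{equation}

\smallskip

\noindent{\it Bounding the multiplicities.}
Set $\f_k=\max(\f+\rho/k,\,m\ell)$ on $Z$. By \eqref{eq:low1} and \eqref{eq:low2} we
have $k\f_k\leq\log|\fa_k|^2+O(1)$ near $x$. Lemma \ref{lem:pole}(1) and (2) yield
$e(\fa_k)\leq k^nM_x(\f_k)$. The functions $\f_k\geq m\ell$ increase almost everywhere
to $\f$, so Lemma \ref{lem:pole}(3) gives
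$$
\limsup_{k\to+\infty}\frac{e(\fa_k)}{k^n}\leq M_x(\f)\leq1 .
$$

\noindent{\it End of the proof.}
Let $0<\beta<\hvol(x)^{1/n}$. For $k$ large we have
$\lct(\fa_k)^n\geq\hvol(x)/e(\fa_k)>(\beta/k)^n$. Thus $|\fa_k|^{-2c}$ is
$\mu$-integrable near $x$ for $c=\beta/k$. We write
\begin{equation}\label{eq:holder}
e^{-\frac{kc}{1+c}\f}=\big(|\fa_k|^2e^{-k\f}\big)^{\frac{c}{1+c}}
\big(|\fa_k|^{-2c}\big)^{\frac1{1+c}} .
\end{equation}
H\"older's inequality shows that $c_x(\f)\geq\beta/(1+\beta/k)$. We let
$k\to+\infty$, and then $\beta\to\hvol(x)^{1/n}$.
\end{proof}

\subsection{The Brezis--Merle inequality}

We first determine the threshold near a given point.

\begin{theorem}\label{thm:local}
Let $D\Subset X$ be a hyperconvex domain, $x\in D$ and $\alpha>0$. If
$\alpha^n<\hvol(x)$, there is an open neighborhood $V\subset D$ of $x$ such that
\begin{equation}\label{eq:local}
\sup_{u\in\T_1(D)}\int_Ve^{-\alpha u}d\mu<+\infty .
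\end{equation}
Conversely, if \eqref{eq:local} holds for some neighborhood $V$ of $x$, then
$\alpha^n\leq\hvol(x)$.
\end{theorem}

\begin{proof}
{\it The uniform bound.}
If the first claim fails, there are neighborhoods $V_j$ shrinking to $x$ and functions
$u_j\in\T_1(D)$ with $\int_{V_j}e^{-\alpha u_j}d\mu\geq j$. By Proposition
\ref{prop:limit}, a subsequence converges to a psh function $u$ with $c_x(u)>\alpha$.
By Theorem B, along this subsequence the integrals of $e^{-\alpha u_j}$ over a fixed
neighborhood of $x$ stay bounded. This is a contradiction.

\smallskip

\noindent{\it Optimality.}
Assume \eqref{eq:local}. Let $\fa$ be $\fm_x$-primary and let $\lambda>e(\fa)$. By
Cartan's Theorem A there are finitely many $f_i\in\cO(X)$ which generate $\fa$ at $x$
and have no other common zero in $\overline D$. We scale them so that
$G_0=\log\sum|f_i|^2\leq-1$ on $\overline D$. By Lemma \ref{lem:pole}(2) there is a
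neighborhood $U\Subset D$ of $x$ with $\int_U(dd^cG_0)^n\leq\lambda$.

Take $C$ so large that $C\rho_D<G_0$ near $\partial U$. Let $G$ be equal to $G_0$ on
$U$ and to $\max(G_0,C\rho_D)$ on $D\setminus U$. Then $G$ is psh, tends to $0$ at
$\partial D$, and is bounded outside any neighborhood of $x$. Fix $s>0$ such that
$\{G<-s\}\Subset U$. For $t>s$ consider
$$
G_t=\max(G,-t)\quad\text{and}\quad w_t=P_D(G_t,s).
$$
By Lemma \ref{lem:key} we have $w_t\leq G_t+s$ and
$$
M(w_t)\leq\int_U(dd^cG_t)^n=\int_U(dd^cG_0)^n\leq\lambda .
$$
Hence $\lambda^{-1/n}w_t\in\T_1(D)$, and $\int_V\exp(-\alpha\lambda^{-1/n}G_t)\,d\mu$
is bounded independently of $t$. Letting $t\to+\infty$ gives
$\alpha\lambda^{-1/n}\leq\lct(\fa)$. Letting $\lambda\to e(\fa)$ gives
$\alpha^n\leq\lct(\fa)^ne(\fa)$.
\end{proof}

\begin{coro}\label{cor:lsc}
The function $\hvol$ is lower semicontinuous on $X$, and $\hvol\leq n^n$.
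\end{coro}

For algebraic singularities these properties are due to Blum-Liu \cite{BL21} and
Liu-Xu \cite{LX19}.

\begin{proof}
Let $0<\alpha^n<\hvol(x)$ and let $V$ be as in \eqref{eq:local}. The converse part of
Theorem \ref{thm:local} applies at each $y\in V$, so $\hvol\geq\alpha^n$ on $V$. The
second claim follows because $\hvol=n^n$ on the dense set
$X_\reg\setminus{\rm Supp}\,\Delta$.
\end{proof}

Envelopes now give a bound up to the boundary, in which only the mass of a sublevel set
appears.

\begin{theorem}\label{thm:BM}
Let $\Omega\Subset X$ be a hyperconvex domain, and let $\alpha>0$ satisfy
$\alpha^n<\min_{\overline\Omega}\hvol$. There is $C>0$ such that, for all
$u\in\T(\Omega)$ and $s\geq0$,
$$
\int_{\{u<-s\}}(dd^cu)^n\leq1\quad\Longrightarrow\quad
\int_\Omega e^{-\alpha u}d\mu\leq Ce^{\alpha s}.
$$
\end{theorem}

\begin{proof}
Choose a hyperconvex domain $D$ with $\Omega\Subset D\Subset X$. Cover
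$\overline\Omega$ by finitely many open sets for which \eqref{eq:local} holds. This
gives $C$ such that $\int_\Omega e^{-\alpha w}d\mu\leq C$ for all $w\in\T_1(D)$. By
Lemma \ref{lem:key}, the envelope $w=P_D(u,s)$ belongs to $\T_1(D)$ and satisfies
$w\leq u+s$ on $\Omega$.
\end{proof}

\subsection{The Moser--Trudinger inequality}

\begin{theorem}\label{thm:MT}
Let $\Omega\Subset X$ be a hyperconvex domain and $0<\beta<\alpha(\Omega)$. There is
$C>0$ such that
\begin{equation}\label{eq:MT}
\int_\Omega\exp\big(\beta\,\Lambda^{-1/n}|u|^{1+1/n}\big)\,d\mu\leq C
\end{equation}
for all $\Lambda>0$ and all $u\in\T(\Omega)$ with $E(u)\leq\Lambda$. Moreover
$\gamma(\Omega)=\frac{n+1}{n}\alpha(\Omega)$.
\end{theorem}

\begin{proof}
{\it Choosing the envelope.}
Fix $t>0$ and set $w_s=P_\Omega(u,s)$. Proposition \ref{prop:energy} gives
$$
\int_0^tM(w_s)\,ds\leq\frac{\Lambda}{n+1}=\int_0^t\frac{\Lambda(t-s)^n}{t^{n+1}}\,ds .
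$$
So there is $s\in[0,t)$ with $M(w_s)\leq\Lambda(t-s)^nt^{-n-1}$. For this $s$,
$$
w:=\frac{\Lambda^{-1/n}\,t^{1+1/n}}{t-s}\,w_s\in\T_1(\Omega).
$$

\noindent{\it Measuring the sublevel sets.}
As $w_s\leq u+s$, we have $w<-\Lambda^{-1/n}t^{1+1/n}$ on $\{u<-t\}$. Fix $\alpha$ with
$\beta<\alpha<\alpha(\Omega)$. Chebyshev's inequality yields
$$
\mu(u<-t)\leq C_\alpha\exp\big(-\alpha\Lambda^{-1/n}t^{1+1/n}\big),
$$
with $C_\alpha$ independent of $u$, $\Lambda$ and $t$. In other words the function
$F=\Lambda^{-1/n}|u|^{1+1/n}$ satisfies $\mu(F>y)\leq C_\alpha e^{-\alpha y}$ for all
$y>0$. This proves \eqref{eq:MT}.

\smallskip

\noindent{\it The threshold.}
Let $\gamma=\frac{n+1}{n}\beta$. Young's inequality reads
$$
\gamma|u|\leq\beta\Lambda^{-1/n}|u|^{1+1/n}+\frac{\gamma}{n+1}\Lambda .
$$
Using \eqref{eq:MT} and letting $\Lambda\searrow E(u)$, we get
\begin{equation}\label{eq:logMT}
\int_\Omega e^{-\gamma u}d\mu\leq C\exp\Big(\frac{\gamma}{n+1}E(u)\Big)
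\quad\text{for all }u\in\T(\Omega).
\end{equation}
Thus $\gamma(\Omega)\geq\frac{n+1}{n}\alpha(\Omega)$.

Conversely, assume that \eqref{eq:logMT} holds for some $\gamma>0$. Let
$u\in\T_1(\Omega)$ and $t>0$. By Lemma \ref{lem:mono} the function $\max(u,-t)$ has mass
at most $1$, hence energy at most $t$. Applying \eqref{eq:logMT} to it gives
$$
\mu(u\leq-t)\leq C\exp\Big(-\frac{n}{n+1}\gamma t\Big).
$$
Therefore $\alpha(\Omega)\geq\frac{n}{n+1}\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Lower semicontinuity is Corollary \ref{cor:lsc}. The lower bound on $\alpha(\Omega)$ is
Theorem \ref{thm:BM} with $s=0$. The upper bound is the converse part of Theorem
\ref{thm:local} with $D=V=\Omega$. Theorem \ref{thm:MT} gives the formula for
$\gamma(\Omega)$.

Finally, suppose that $\Delta=0$ and that $p\in\Omega$ is the only singular point in
$\overline\Omega$. Then $\hvol=n^n\geq\hvol(p)$ on $\overline\Omega\setminus\{p\}$, so
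both bounds on $\alpha(\Omega)^n$ are equal to $\hvol(p)$.
\end{proof}

\section{Compact varieties and families}

We close with two further applications of the results of Section 2.

\subsection{Tian's invariant}

Let $(X,\Delta)$ be a compact log terminal pair with a K\"ahler form $\omega$. Tian's
invariant $\alpha(\omega)$ is the supremum of those $\alpha\geq0$ for which
$\int_Xe^{-\alpha\f}d\mu$ is bounded on the set $\mathcal P$ of $\omega$-psh functions
with $\sup_X\f=0$. For manifolds the next result is due to Demailly (see the appendix
to \cite{CS08}). With Theorem B at hand, we can argue as he does.

\begin{coro}\label{cor:tian}
One has $\alpha(\omega)=\inf\{c_x(\f),\ \f\in\mathcal P,\ x\in X\}$. If $\omega$ is the
curvature of a hermitian metric on an ample line bundle $L$, then $\alpha(\omega)$
equals the global log canonical threshold
$$
\lct(L):=\inf\{k\,c_x(\log|S|^2),\ k\geq1,\ 0\neq S\in H^0(X,kL),\ x\in X\}.
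$$
\end{coro}

\begin{proof}
Clearly $\alpha(\omega)\leq c_x(\f)$ for all $\f$ and $x$. If $\alpha>0$ is smaller than
the infimum of these numbers, then $\f\mapsto\int_Xe^{-\alpha\f}d\mu$ is finite on
$\mathcal P$, and it is continuous for the $L^1$ topology by Theorem B. It is bounded
since $\mathcal P$ is compact. This proves the first claim.

The functions $\frac1k\log|S|^2$ are $\omega$-psh, so $\alpha(\omega)\leq\lct(L)$. For
the reverse inequality, fix an affine open set
$W\subset X_\reg\setminus{\rm Supp}\,\Delta$ and a coordinate ball $B\Subset W$. The
metric defined by $\mu$ on $K_W^{-1}$ has curvature at least $-C\omega$. Given
$\f\in\mathcal P$ and $k\geq1$, pick $y\in B$ near which $e^{-k\f}$ is integrable.
H\"ormander's theorem on $W$, with an additional logarithmic pole at $y$, produces a
section $S$ of $(k+m)L$ such that
$$
S(y)\neq0\quad\text{and}\quad\int_W|S|^2e^{-k\f}d\mu<+\infty .
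$$
Here $m$ only has to absorb $C\omega$ and the curvature of the pole, so it is
independent of $k$. The section extends to $X$ as in Section \ref{sec:L2}.

If $0<\beta<\lct(L)$, then $|S|^{-2c}$ is $\mu$-integrable for $c=\beta/(k+m)$. Using
\eqref{eq:holder} with $S$ in place of $\fa_k$, we find
$c_x(\f)\geq k\beta/(k+m+\beta)$ for all $x$. We conclude by letting $k\to+\infty$.
\end{proof}

\subsection{Varying the complex structure}

Let $\cX$ be a normal space of dimension $n+1$ and let $\pi:\cX\to\mathbb D$ be a
holomorphic map whose fibers $X_t$ are reduced, normal and of pure dimension $n$. Let
$\sigma$ be a generator of $rK_\cX$. We denote by $\cX^\circ$ the open set where $\cX$
is smooth and $\pi$ is a submersion; it meets each fiber along its regular locus. The
restriction of $\sigma/(d\pi)^{\otimes r}$ generates $rK_{X_t}$ and defines a measure
$\mu_t$ on $X_t$.

Let $t_j\to0$. We say that psh functions $\f_j$ on $X_{t_j}$ converge to a psh function
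$\f$ on $X_0$ if they do so in $L^1_{\rm loc}$ in the local product coordinates of
$\cX^\circ$. Uniform integrability in such families has been studied in
\cite{DGG23,PT25}. The following result reaches the exponent of the limit function, and
makes no assumption on energies or Lelong numbers.

\begin{theorem}\label{thm:family}
Assume that $X_0$ is log terminal and that $\f_j\leq0$ converge to $\f$. If $x\in X_0$
and $0<c<c_x(\f)$, then $e^{-c\f_j}\mu_{t_j}$ converges weakly to $e^{-c\f}\mu_0$ in a
neighborhood of $x$ in $\cX$.
\end{theorem}

\begin{proof}
{\it Setting up.}
We take $c=1$ and embed a neighborhood of $x$ in a ball $B_{3R}\subset\C^N$ centered at
$x$. For linear maps $q$, the functions
$(dq_1\wedge\dots\wedge dq_n\wedge d\pi)^{\otimes r}/\sigma$ are holomorphic on $\cX$.
Hence the sets $Z_t=X_t\cap B_{2R}$ are charts with a common constant $A$.

Let $\rho=\log\sum|h_i|^2\leq0$, where the $h_i$ are local equations of
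$\cX\setminus\cX^\circ$. Since $X_0$ is log terminal, a log resolution shows that
$c_x(\rho_{|X_0})>0$. By H\"older's inequality we can fix $\eta>0$ such that
$c_x(\f+\eta\rho)>1$. Set
$$
u=\f+\eta\rho\ \text{ on }X_0,\qquad u_j=\f_j+\eta\rho\ \text{ on }X_{t_j}.
$$
After shrinking $R$ and subtracting a constant from $\f$ and the $\f_j$, we can assume
that $e^{-(1+\e)u}$ is $\mu_0$-integrable on $B_{3R}$ for some $0<\e\leq1$, and that $u$
extends to a negative psh function on $B_{3R}$. Convolution then provides smooth psh
functions $v_k\leq0$ near $\overline B_{2R}$ which decrease to $u$ on $X_0$.

\smallskip

\noindent{\it Applying the stability estimate.}
Fix $k$. On $Z_{t_j}\cap\{u_j\geq v_k-3\}$, both $\f_j$ and $\rho$ are bounded below
independently of $j$. These sets therefore lie in a fixed compact subset of $\cX^\circ$,
where $\mu_t$ depends smoothly on $t$ and $u_j\to u$ in measure. Let $\delta_{j,k}$ be
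the number $\delta$ attached to $(u_j,v_k)$ in Proposition \ref{prop:stab}, and let
$F_k=X_0\cap\overline B_{2R}\cap\{u\leq v_k-1\}$. We obtain
$$
\limsup_{j}\delta_{j,k}\leq\frac1\e\int_{F_k}e^{-(1+\e)u}d\mu_0 .
$$
By the Poincar\'e-Lelong formula, the area measures of the fibers converge weakly to
that of $X_0$. So a small neighborhood of $\cX\setminus\cX^\circ$ has small area in
$Z_{t_j}$ for all large $j$, and
$$
\limsup_j\Vol\big(Z_{t_j}\cap\{u_j<v_k-1\}\big)\leq\Vol(F_k).
$$
Both right-hand sides tend to $0$ as $k\to+\infty$. Proposition \ref{prop:stab} thus
applies for $k$ large and $j\geq j(k)$. As $u_j\leq\f_j$, it gives
\begin{equation}\label{eq:tail}
\lim_{k\to+\infty}\limsup_{j\to+\infty}
\int_{B_R\cap\{u_j\leq v_k-2\}}e^{-\f_j}d\mu_{t_j}=0 .
\end{equation}

\noindent{\it End of the proof.}
For fixed $k$, the functions $\theta(u_j-v_k+1)e^{-\f_j}$ are uniformly bounded and
vanish outside a compact subset of $\cX^\circ$. Hence
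$$
\theta(u_j-v_k+1)\,e^{-\f_j}\mu_{t_j}\longrightarrow\theta(u-v_k+1)\,e^{-\f}\mu_0
$$
weakly on $B_R$. The left-hand side differs from $e^{-\f_j}\mu_{t_j}$ by a measure whose
mass on $B_R$ is at most the integral in \eqref{eq:tail}. The right-hand side tends to
$e^{-\f}\mu_0$ as $k\to+\infty$. The theorem follows.
\end{proof}

\end{document}
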